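\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\GM}{\operatorname{GM}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ex}{\operatorname{ex}}
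\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The growth of the Gouv\^ea--Mazur function]{The Gouv\^ea--Mazur function is linear up to a factor $C^{\log^* h}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\GM(h)$ be the $p$-adic precision in the weight that determines the multiplicity of $h$ as a slope of $U_p$. For every prime $p$ and every tame level we prove that $h/C\le \GM(h)\le C^{\log^*h}h$ for large integers $h$. The upper bound holds for all large rational $h$, and nothing is assumed about residual Galois representations. We also show that in each large weight $k$, all but $C^{\log^*k}$ slopes of $T_p$ are at most $\frac{k-1}{p+1}+O(\log^4k)$.
\end{abstract}

\maketitle

This article determines how fast the Gouv\^ea--Mazur function grows, up to a factor that is eventually smaller than every iterated logarithm. We first state the results and explain where the difficulty lies.

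Fix a prime $p$ and an integer $N\ge1$ prime to $p$, and put $\Gamma=\Gamma_1(N)\cap\Gamma_0(p)$. For a rational number $h>0$, let $d(k,h)$ count the eigenvalues of $U_p$ on $M_k(\Gamma)$ with $p$-adic valuation $h$. Let $\GM(h)$ be the least integer $n\ge0$ such that
\begin{equation*}
k,k'>h+1\ \text{ and }\ k\equiv k' \bmod (p-1)p^n\quad\Longrightarrow\quad d(k,h)=d(k',h).
\end{equation*}
Gouv\^ea and Mazur (\cite{GM}) predicted that $n=\lceil h\rceil$ suffices, at least for $k,k'\ge 2h+2$. Coleman (\cite{Coleman}) proved that $\GM(h)$ is finite, and Wan (\cite{Wan}) obtained a bound quadratic in $h$. Buzzard and Calegari (\cite{BC}) then disproved the prediction, which left the order of growth open. Bergdall (\cite{Bergdall}) came at the problem from the other side. He bounded the sizes of constant slope families from above, and found numerically that $\mathcal L$-invariants govern the jumps of $d(k,h)$.

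Since then, Liu, Truong, Xiao, and Zhao (\cite{LTXZ}) have proven the ghost conjecture of Bergdall and Pollack (\cite{BP}) for $p\ge11$ and for residual representations that are absolutely irreducible, but reducible and very generic at $p$. With work of Ren (\cite{Ren}), this gives a linear bound on the corresponding part of $M_k(\Gamma)$. See \cite{Wang} for non-generic cases. The ghost conjecture does not apply to residual representations that are irreducible at $p$, and these are the source of the counterexample in \cite{BC}. For the whole space, with $p$ and $N$ arbitrary, we know of no published improvement on the quadratic bound.

Let $\log^*h$ be the number of times one must apply $\log$ to $h$ to reach a number $\le1$. We prove that there is a constant $C=C(p,N)$ such that
\begin{equation}\label{eqn:intro-gm}
C^{-1}h\le \GM(h)\le C^{1+\log^*h}\,h .
\end{equation}
The upper bound holds for all $h\ge1$ and the lower bound for all large integers $h$ (see Theorem \ref{thm:gm}). The primes $2$ and $3$ are included. We do not obtain a linear upper bound; Section \ref{sec:gouvea} says exactly where the extra factor enters.

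The main obstacle is a possible excess of eigenforms whose $T_p$-slope is well above Gouv\^ea's empirical bound $\frac{k-1}{p+1}$ (\cite{Gouvea}). Such forms exist, for instance CM forms with $a_p=0$. Roughly speaking, if $A$ of them behaved like one Jordan block, then their slopes would settle down only at precision about $Ah$. So their number has to be controlled in every weight, without exception. We prove that
\begin{equation}\label{eqn:intro-gouvea}
v_p(a_p)\le \frac{k-1}{p+1}+C\log^4k
\end{equation}
for all but $C^{1+\log^*k}$ eigenvalues $a_p$ of $T_p$ on $S_k(\Gamma_1(N))$ (see Theorem \ref{thm:gouvea}). Earlier results toward Gouv\^ea's bound (\cite{Arsovski,LTXZ}) constrain the eigenforms whose residual representation is reducible at $p$.

Here is the method. We divide the $n$-th coefficient of a characteristic series of $U_p$ by a ghost polynomial, and obtain a meromorphic function $R_n$ of the weight. We must show that many consecutive $R_n$ cannot all be very small at the same weight. This is first done at weights that keep away from the most significant poles. Close to such a pole the Newton polygon acquires a long segment. There we bound the number of small coefficients at an end of the segment in terms of the same quantity on a logarithmically smaller scale. Iterating produces $\log^*$.

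Several ingredients are borrowed. The ghost polynomials are those of \cite{BP}, and the use of the Atkin--Lehner operator to force minors of $U_p$ to vanish is from \cite{LTXZ}. Our Hodge bound is a variant, with partial divided powers, of the estimate of Liu, Wan, and Xiao (\cite{LWX}), who also test sharpness at classical weights. The gluing in Section \ref{sec:model} imitates a construction of Breuil and Pa\v sk\=unas (\cite{BrPa}). No Galois representations are used.

\subsection*{Organization}
Section \ref{sec:model} replaces modular forms by an explicit matrix, and Section \ref{sec:ghost} computes valuations of ghost polynomials. Sections \ref{sec:hodge} and \ref{sec:poles} bound minors from above. Sections \ref{sec:base} and \ref{sec:edges} bound coefficients from below, the latter containing the recursion. We prove \eqref{eqn:intro-gm} in Section \ref{sec:gm} and \eqref{eqn:intro-gouvea} in Section \ref{sec:gouvea}.

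\subsection*{Notations}
We write $v=v_p$ for the valuation on $\C_p$ with $v(p)=1$. For a Laurent series over $\C_p$, $v$ means the least valuation of a coefficient. We let $\cO$ be the ring of integers in a sufficiently large finite extension of $\Q_p$. The letter $C$ denotes a positive constant that may change from line to line. It and all implied constants depend only on $p$ and $N$, unless we say otherwise. An interval such as $[1,n]$, when used as a set of indices, is an interval of integers.

\section{A free model for modular symbols}\label{sec:model}

We use the variable $y=k-1$. Fix an integer $\sigma$ with $p^\sigma\ge1000$ and put
\begin{equation*}
q=(p-1)p^\sigma,\qquad Q=p^{\sigma+1},\qquad \theta=1-1/Q.
\end{equation*}
It is enough to treat one class $b_\circ \bmod q$ at a time. Let $\cP$ be the set of positive integers in this class, and let $\D=b_\circ+q\cO_{\C_p}$. We write $v_\D$ for the Gauss valuation of a meromorphic function on $\D$. For $x,y\in\D$ put
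\begin{equation*}
\delta_x(y)=(y-x)/q,\qquad v_x(y)=v(\delta_x(y)).
\end{equation*}

Let $\Sigma$ be the monoid of $\gamma=\smat{a_1}{a_2}{a_3}{a_4}\in M_2(\Z_p)$ with $p\mid a_3$, $p\nmid a_4$, and $\det\gamma\ne0$. Let $\Sigma_1\subset\Sigma$ be defined by $p\mid a_1$. In weight $y\in\D$, the monoid $\Sigma$ acts on the Tate algebra in $z$ by
\begin{equation*}
(f|\gamma)(z)=(a_3z+a_4)^{y-1}f(\gamma z).
\end{equation*}
The power is defined by the binomial series, with $a_4^{y-1}=a_4^{b_\circ-1}(a_4^q)^{(y-b_\circ)/q}$. Let $b\in\cP$ and let $t\ge0$ be an integer. On the disc $v_b(y)\ge t$, counting multiples of $p,\dots,p^{\sigma+t}$ in the numerator gives $v\binom{y-1}{i}\ge -v(\floor{i/p^{\sigma+t}}!)$. If $\gamma\in\Sigma_1$ then $\gamma z\in\Z_p[\![pz]\!]$, so on this disc
\begin{equation}\label{eqn:entry}
v(\text{coefficient of $z^i$ in $z^j|\gamma$})\ge i-v(\floor{i/p^{\sigma+t}}!).
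\end{equation}
In weight $b$, the space $V_b$ of polynomials of degree $<b$ over $\cO[1/p]$ is stable, and $\mathrm{GL}_2(\Q_p)$ acts on it.

Let $\mathcal X$ be the set of vectors of order $N$ in $(\Z/N)^2$. The $\mathrm{GL}_2(\Z[1/p])$-module $H=\mathrm{Div}^0(\mathbf P^1(\Q))\otimes\cO[\mathcal X]$ is finitely generated over $\Lambda_0=\cO[\Gamma_0(p)]$, by Manin's continued fraction argument. Put $\tau=\smat0{-1}p0$ and $\gamma_a=\smat0{-1}1a$. With the convention $(\varphi|\gamma)(x)=\varphi(\gamma x)|\gamma$, define operators on $\Hom_{\Gamma_0(p)}(H,V_b)$ by
\begin{equation}\label{eqn:operators}
W\varphi=\varphi|\tau,\qquad \Tr\varphi=\varphi+\sum_{a=0}^{p-1}\varphi|\gamma_a,\qquad U=W(\Tr-1).
\end{equation}
By Shapiro's lemma this is the space of modular symbols of level $\Gamma$ and weight $b+1$. Since $\tau\gamma_a=-\smat1a0p$, the operator $W^{-1}UW$ is $U_p$. On the image of $\Tr$, which is the space of symbols of level $\Gamma_1(N)$, the operator $\Tr W$ is $T_p$. The Eisenstein slopes are $0$ and $b$. So for $0<h<b$, the Eichler--Shimura isomorphism shows that $h$ has multiplicity $2d(b+1,h)$ as a slope of $U$.

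The central element $\tau^2$ has finite order on $H$. Hence the symbols are the direct sum of the spaces $\Hom_{\Gamma_0(p)}(H_\epsilon,V_b)$, where $H_\epsilon=H/(\tau^2-\epsilon)H$ and $\epsilon$ runs over finitely many roots of unity. Fix $\epsilon$. The rings
\begin{equation*}
\Lambda_1=\cO[\mathrm{SL}_2(\Z)],\qquad \Lambda_2=\cO[\langle\Gamma_0(p),\tau\rangle]/(\tau^2-\epsilon)
\end{equation*}
are free over $\Lambda_0$, of ranks $p+1$ and $2$.

\begin{lemma}
There is a $\Lambda_0$-module $\mathcal F$ whose structure extends both to that of a free $\Lambda_1$-module, of even rank $m$, and to that of a free $\Lambda_2$-module, together with a surjection $\mathcal F\to H_\epsilon$ that is linear for both structures.
\end{lemma}
\begin{proof}
Choose surjections $f_i:\mathcal F_i\to H_\epsilon$ from finite free $\Lambda_i$-modules of the same rank over $\Lambda_0$. Choose $\Lambda_0$-linear maps $u_1,u_2$ with $f_1=f_2u_1$ and $f_2=f_1u_2$. On $\mathcal F_1\oplus\mathcal F_2$ we have
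\begin{equation*}
(f_1,0)\smat1{u_2}01=(f_1,f_2)=(0,f_2)\smat10{u_1}1 .
\end{equation*}
Since $\mathcal F_1\simeq\mathcal F_2$ over $\Lambda_0$, the surjections $(f_1,0):\mathcal F_1^2\to H_\epsilon$ and $(0,f_2):\mathcal F_2^2\to H_\epsilon$ are isomorphic over $\Lambda_0$.
\end{proof}

Put $M=(p+1)m$. Choose a $\Lambda_0$-basis $e_1,\dots,e_M$ of $\mathcal F$ with $\tau e_i=e_{M+1-i}$ for $i\le M/2$. The formulas \eqref{eqn:operators} define operators on $\Hom_{\Gamma_0(p)}(\mathcal F,V_b)=V_b^M$ that extend those on $\Hom_{\Gamma_0(p)}(H_\epsilon,V_b)$. Since $\Gamma_0(p)\gamma_a\tau\subset\Sigma_1$, the operator $U$ is given by an $M\times M$ matrix over $\cO[\Sigma_1]$ independent of $b$. It therefore defines a compact operator $U_y$ for every $y\in\D$.

We regard $U$ as an infinite matrix of analytic functions on $\D$. The basis vector with index $I=Mj+i$ is $p^{j/2}z^j$ in the $i$-th coordinate, and we put $\deg I=j$. When $b$ is understood, write $I^*=Mb+1-I$. Because $\Tr/(p+1)$ is a projector of rank $mb$, and $z^j|\tau=\pm(pz)^{b-1-j}$, we have the following facts for $b\in\cP$.
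\begin{itemize}
\item[(M1)] $U_b$ preserves the span $V_b^M$ of the first $Mb$ basis vectors, and $U_b+W$ has rank $mb$ on it.
\item[(M2)] On $V_b^M$ we have $W=\pi_bw$, where $\pi_b$ is a scalar of valuation $(b-1)/2$ and $w^2=1$. The non-zero entries of $w$ are roots of unity in the positions $(I,I^*)$.
\item[(M3)] $v(\det(U_b\mid V_b^M))=Mb(b-1)/2+mb$.
\end{itemize}
Write $\det(1-tU)=\sum_n(-t)^nc_n$.

\begin{lemma}\label{lemma:reduction}
Let $h>0$ and let $B\subset\D$ be a closed disc. Suppose that, for each $\epsilon$, the set of $n$ minimizing $v(c_n(y))-nh$ is independent of $y\in B$. Then $d(b+1,h)$ is the same for all $b\in\cP\cap B$ with $b>h$.
\end{lemma}
\begin{proof}
By hypothesis the slope $h$ factor of $\det(1-tU)$ splits off over $B$. Riesz theory (\cite[Section A4]{Coleman}) gives a finite projective $\cO(B)$-module whose fibers are the slope $h$ subspaces. For $b>h$ the fiber at $b$ lies in $V_b^M$, since \eqref{eqn:entry} shows that all slopes on the quotient by $V_b^M$ are at least $b$. Vanishing on $\ker(\mathcal F\to H_\epsilon)$ is a system of linear equations with coefficients in $\cO(B)$, and its rank is constant outside a finite set. So $d(b+1,h)$ is constant outside a finite set. It is also $p$-adically locally constant for $b>h$, by Coleman's theorem (\cite{Coleman}, see also \cite{Buzzard}). Thus there are no exceptions.
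\end{proof}

\section{Ghost polynomials}\label{sec:ghost}

We call $mb$ and $pmb$ the \emph{edges} of $b\in\cP$, and $Mb/2$ its \emph{center}. Following \cite{BP}, put
\begin{equation*}
m_n(b)=\max(0,\min(n-mb,\,pmb-n)),\qquad g_n=p^{\theta n^2/2M}\prod_{b\in\cP}\delta_b^{m_n(b)}.
\end{equation*}
Put $R_n=c_n/g_n$ and $\mu_n=g_n/g_{n-1}$. Then
\begin{equation}\label{eqn:ratio}
\frac{\mu_{n+1}}{\mu_n}=p^{\theta/M}\prod_{b\text{ with edge }n}\delta_b\prod_{b\text{ with center }n}\delta_b^{-2}.
\end{equation}
We will use two elementary facts about a set of $j\ge1$ consecutive integers $u$. First, $\sum v(x-u)\le\max v(x-u)+j-1$ for every $x\in\cO_{\C_p}$. Second, if no $u$ is zero, then $\sum v(u)=\max v(u)+j/(p-1)+O(\log(j+1))$.

\begin{lemma}\label{lemma:touch}
For $b\in\cP$ we have $v(g_{Mb}(b))=v(\det(U_b\mid V_b^M))+O(1)$.
\end{lemma}
\begin{proof}
Put $\Phi(\beta)=\sum_{0<u<\beta}(\beta-u)v(u)$ and $\Phi_0(\beta)=\sum_{0<u<\beta}(\beta-u)=(\beta^2-\beta)/2+O(1)$. Then $\Phi(p\beta)=p\Phi(\beta)+p\Phi_0(\beta)$. With $\beta=b/q$,
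\begin{align*}
\sum_{u>0}m_{Mb}(b+qu)v(u)&=mq\bigl(\Phi(p\beta)-(p+1)\Phi(\beta)+p\Phi(\beta/p)\bigr)\\
&=pmq\bigl(\Phi_0(\beta)-\Phi_0(\beta/p)\bigr)=\frac{Mb^2}{2Q}-\frac{(p-1)mb}{2}+O(1).
\end{align*}
Add $\theta Mb^2/2$ and compare with (M3).
\end{proof}

Define
\begin{equation*}
\ell_b=\ell_b(n)=\bigl|n-\tfrac12-Mb/2\bigr|/M .
\end{equation*}
We say $b$ is \emph{active} at $n$ if $mb<n\le pmb$. In that case $\mu_n=\delta_b^{\varepsilon}\hat\mu_n$ with $\hat\mu_n(b)\ne0,\infty$, where $\varepsilon=1$ if $n\le Mb/2$ and $\varepsilon=-1$ otherwise. Put
\begin{equation*}
L_n(b)=\varepsilon\, v\bigl(\pi_b/\hat\mu_n(b)\bigr),\qquad
\mathcal U_n(b)=\{u\in\Z: |mqu-(p-1)mb/2|<M\ell_b\}.
\end{equation*}
The elements of $\mathcal U_n(b)$ are positive.

\begin{lemma}\label{lemma:L}
If $b$ is active at $n$, then $L_n(b)=L_{Mb+1-n}(b)+O(1)$ and
\begin{equation*}
L_n(b)=\ell_b+\max_{u\in\mathcal U_n(b)}v(u)+O(\log(2+\ell_b)),
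\end{equation*}
where an empty maximum is $0$.
\end{lemma}
\begin{proof}
Put $J=n/M$, $\beta=(pmb-n)/(pmq)$, and $\Phi_1(x)=\sum_{0<u\le x}v(u)$. The exponent of $\delta_{b+qu}$ in $\hat\mu_n$ is $1$ for $0<u<(n-mb)/(mq)$ and $-1$ for $-\beta\le u<0$, except that the sign is reversed for $0<-\varepsilon u<2\ell_b/q$. Since $\Phi_1(\beta)=\Phi_1(p\beta)-\floor\beta$, we get
\begin{equation*}
v(\hat\mu_n(b))=\theta J+\beta+2\varepsilon\Phi_1(2\ell_b/q)-\varepsilon\sum_{u\in\mathcal U_n(b)}v(u)+O(1).
\end{equation*}
Now $\theta J+\beta=J+(b-2J)/q$, so
\begin{equation*}
L_n(b)=(1-2/q)\ell_b-2\Phi_1(2\ell_b/q)+\sum_{u\in\mathcal U_n(b)}v(u)+O(1).
\end{equation*}
The main terms depend only on $b$ and $\ell_b$, which proves the first claim. The second follows because $\mathcal U_n(b)$ has $2(p+1)\ell_b/q+O(1)$ elements.
\end{proof}

\section{A Hodge bound for minors}\label{sec:hodge}

For finite sets $\zeta,\xi$ of positive integers with $|\zeta|=|\xi|$, let $\Delta_{\zeta\xi}$ be the minor of $U$ with rows $\zeta$ and columns $\xi$. Fix an integer $n\ge1$, the \emph{base index}, and put
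\begin{equation*}
\Omega_{\zeta\xi}=\Delta_{\zeta\xi}\,\mu_n^{\,n-|\zeta|}/g_n .
\end{equation*}
The sum of the $\Omega_{\zeta\zeta}$ with $|\zeta|=n$ is $R_n$, and the sum with $|\zeta|=n-1$ is $R_{n-1}$.

The \emph{defects} of $(\zeta,\xi)$ are the elements of the symmetric differences $\zeta\triangle[1,n]$ and $\xi\triangle[1,n]$, counted separately. The \emph{distance} of a defect $I$ is $|I-n|/M$. Let $\|\zeta,\xi\|$ be the sum of the distances, and let $\kappa(t)$ be the number of defects with distance at least $t$. Note that
\begin{equation}\label{eqn:defects}
\bigl||\zeta|-n\bigr|\le\kappa(0)\le C\bigl(1+\|\zeta,\xi\|^{1/2}\bigr).
\end{equation}

\begin{proposition}\label{prop:hodge}
\leavevmode
\begin{enumerate}
\item $v_\D(\Omega_{\zeta\xi})\ge0.49\,\|\zeta,\xi\|-C$.
\item Let $J_0\in q\Z_{>0}$. Suppose all elements of $\zeta$, but not all elements of $\xi$, have degree $<J_0$. Then $v_\D(\Omega_{\zeta\xi})\ge v(J_0)-C'$, where $C'$ also depends on upper bounds for $\|\zeta,\xi\|$ and $|n-MJ_0|$.
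\end{enumerate}
\end{proposition}
\begin{proof}
Put $\nu(i)=v(\floor{i/p^\sigma}!)$ and $\tilde\nu(i)=v(\floor{i/Q}!)$, so that $\nu(i)-\tilde\nu(i)=\floor{i/Q}$. We extend functions of the degree additively to sets of indices, and put $\ex(\zeta)=\deg\zeta-\deg[1,|\zeta|]$. Let $\Delta^0_{\zeta\xi}=p^{(\deg\zeta-\deg\xi)/2}\Delta_{\zeta\xi}$ be the minor in the basis $z^j$. We claim that, for any matrix over $\cO[\Sigma_1]$,
\begin{equation}\label{eqn:pd}
v_\D(\Delta^0_{\zeta\xi})\ge\deg\zeta-\nu(\zeta)+\tilde\nu(\xi)-2\ex(\xi)/Q .
\end{equation}

The series $\sum f_i(y)(pz)^i$ with $v_\D(f_i)\ge-\nu(i)$ form a ring $\mathcal B$ that contains $(a_3z+a_4)^{y-1}$. Put $\wp=z^p-z$ and $\wp_j=z^{j-p\floor{j/p}}\wp^{\floor{j/p}}$. For $\gamma\in\Sigma_1$ we have $\wp(\gamma z)\in p\Z_p+pz\Z_p[\![pz]\!]$. Also $\nu(l)-\nu(i)\le v(l!/i!)\le v\binom li+l-i$ for $i\le l$. The binomial theorem therefore gives $\wp(\gamma z)^l\in p^{\nu(l)}\mathcal B$, and so
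\begin{equation}\label{eqn:wp}
\wp_j|\gamma\in p^{\tilde\nu(j)}\mathcal B .
\end{equation}

Next write $z^j=\sum_{i\le j}a_{ij}\wp_i$ with $a_{ij}\in\Z$. Suppose $i<c\le j$ and $Q\mid c$. The $\wp_l$ with $l\in\Z$ form a topological basis of $\Z(\!(1/z)\!)$, and in that ring
\begin{equation*}
z^j=\wp^{c/p}\sum_{t\ge0}(-1)^t\binom{-c/p}{t}z^{j-c-(p-1)t}.
\end{equation*}
Only the terms with $1\le t\le j-i$ can involve $\wp_i$. Thus
\begin{equation*}
v(a_{ij})\ge v(c)-1-\floor{\log_p(j-i)}\ge v(c/Q)-(j-i)/Q.
\end{equation*}
Since $\tilde\nu(j)-\tilde\nu(i)\le\max_cv(c/Q)+(j-i)/Q$, we get $v(a_{ij})\ge\tilde\nu(j)-\tilde\nu(i)-2(j-i)/Q$. This is trivially true if there is no such $c$. Together with \eqref{eqn:wp} and the Cauchy--Binet formula, it proves \eqref{eqn:pd}.

We now transpose. Let $\gamma_{ij}$ be the coefficient of $z^i$ in $z^j|\gamma$, and put $\beta_j=p^j\binom{y-1}j$. Then
\begin{equation*}
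\sum_{i,j}\beta_j\gamma_{ij}z^iz'^j=(a_4+a_3z+pa_2z'+pa_1zz')^{y-1}.
\end{equation*}
Hence $\beta_j\gamma_{ij}=\beta_i\gamma'_{ji}$ for $\gamma'=\smat{a_1}{a_3/p}{pa_2}{a_4}\in\Sigma_1$. Moreover $v_\D(\beta_j)=j-\nu(j)+O(1)$. Applying \eqref{eqn:pd} to the transposed matrix gives
\begin{equation}\label{eqn:dual}
v_\D(\Delta^0_{\zeta\xi})\ge\deg\zeta-\nu(\zeta)+\tilde\nu(\zeta)-2\ex(\zeta)/Q-O(\kappa(0)).
\end{equation}

Let $T_\zeta$ and $T_\xi$ be the contributions of $\zeta$ and $\xi$ to $\|\zeta,\xi\|$. The function $i-\floor{i/Q}-\theta(i+\frac12)$ is periodic with mean zero. So, up to errors $O(1+\kappa(0))$, we have
\begin{equation*}
\deg\zeta-\nu(\zeta)+\tilde\nu(\zeta)=v_\D(g_n\mu_n^{|\zeta|-n})+\theta T_\zeta,\qquad \ex(\zeta)\le T_\zeta,
\end{equation*}
and $\deg\xi-\deg\zeta=T_\xi-T_\zeta$. Thus \eqref{eqn:dual} gives
\begin{equation*}
v_\D(\Omega_{\zeta\xi})\ge(\tfrac12-\tfrac3Q)T_\zeta+\tfrac12T_\xi-O(1+\kappa(0)),
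\end{equation*}
and (a) follows from \eqref{eqn:defects}. For (b) we may assume $v(J_0)$ is large. Then $\tilde\nu$ jumps by $v(J_0/Q)$ at $J_0$, and by bounded amounts nearby. So $\tilde\nu(\xi)-\tilde\nu(\zeta)\ge v(J_0)-C'$, and we use \eqref{eqn:pd} in place of \eqref{eqn:dual}.
\end{proof}

\section{Poles and their removal}\label{sec:poles}

We keep the base index $n$.

\begin{lemma}\label{lemma:orders}
Let $b\in\cP$.
\begin{enumerate}
\item $\ord_b\Omega_{\zeta\xi}\ge-\kappa(\ell_b)$, and there is no pole at $b$ unless $b$ is active.
\item Let $n_0$ be an edge of $b$ that lies between $n-\frac12$ and $|\zeta|$. Suppose the center of $b$ does not lie between $n-\frac12$ and $n_0$. Then $\ord_b\Omega_{\zeta\xi}\ge\bigl||\zeta|-n_0\bigr|-\kappa(\ell_b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the columns $I\in\xi$ with $I\le Mb$ and $I^*\notin\zeta$. On the rows $\zeta$, these columns of $U_b$ agree with those of $U_b+W$. So they span a space of dimension at most $mb$.

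If $n\le Mb/2$, each remaining element of $\xi$ accounts for its own element of $\zeta$ or $\xi$ above $Mb/2$. So we have considered at least $|\zeta|-\kappa(\ell_b)$ columns. Now let $n>Mb/2$. At least $Mb-|\zeta|$ indices $I\le Mb$ have $I^*\notin\zeta$. Each of them that is not in $\xi$ accounts for its own element of $[1,Mb/2]$ missing from $\zeta$ or $\xi$. So we have considered at least $Mb-|\zeta|-\kappa(\ell_b)$ columns.

A determinant vanishes to order at least its corank. Hence $\ord_b\Delta_{\zeta\xi}$ is at least $|\zeta|-mb-\kappa(\ell_b)$ in the first case and $pmb-|\zeta|-\kappa(\ell_b)$ in the second. It is also non-negative. The order of $g_n\mu_n^{|\zeta|-n}$ is respectively $|\zeta|-mb$ or $pmb-|\zeta|$ if $b$ is active, and it is $0$ otherwise. Both claims follow.
\end{proof}

Any one pole can be removed by a unipotent transformation of the minors. For $b$ active, put
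\begin{equation*}
\alpha=(\pi_b/\hat\mu_n(b))^{\varepsilon}\,\delta_b^{-1},\qquad\text{so that}\qquad v(\alpha(y))=L_n(b)-v_b(y).
\end{equation*}

\begin{proposition}\label{prop:removal}
Let $b$ be active. There are meromorphic functions $\Omega^b_{\zeta\xi}$ on $\D$, regular at $b$, with the following properties.
\begin{enumerate}
\item $\Omega^b_{\zeta\xi}-\Omega_{\zeta\xi}$ is a finite sum of terms $c\alpha^j\Omega_{\zeta'\xi'}$, and also a finite sum of terms $c\alpha^j\Omega^b_{\zeta'\xi'}$. In each term $c\in\cO$, $1\le j\le\kappa(\ell_b)$, and
\begin{equation*}
\|\zeta',\xi'\|\ge\|\zeta,\xi\|-2j\ell_b-2v(c)-O(j).
\end{equation*}
\item $v_\D(\Omega^b_{\zeta\xi})\ge0.48\,\|\zeta,\xi\|-C$.
\item At points of $\cP$ other than $b$, Lemma \ref{lemma:orders}(a) holds for $\Omega^b_{\zeta\xi}$. So does Lemma \ref{lemma:orders}(b), provided $\varepsilon=1$ and $|\zeta|<n$.
\item If $\varepsilon=1$ and $\zeta,\xi\subset[1,Mb]$, then $\Omega^b_{\zeta\xi}=(\mu_n^n/g_n)\det(U/\mu_n+\alpha w)_{\zeta\xi}$.
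\end{enumerate}
\end{proposition}
\begin{proof}
Put $\phi=\hat\mu_n/\hat\mu_n(b)$, so $\phi(b)=1$.

First let $\varepsilon=1$. Let $P$ be the matrix that equals $W$ on the first $Mb$ columns and $-U_b$ on the others. Define
\begin{equation*}
\Omega^b_{\zeta\xi}=\det(U+\phi P)_{\zeta\xi}\,\mu_n^{\,n-|\zeta|}/g_n .
\end{equation*}
This is regular at $b$ because $U_b+P$ has rank $mb$. Since $\phi\pi_b/\mu_n=\alpha$, part (d) holds. Expand the determinant in the entries of $P$. Each use of $P_{II'}$ deletes a row $I$ and a column $I'$, and contributes $\pm\alpha P_{II'}/\pi_b$. If $P_{II'}\ne0$ then $I+I'>Mb$. By (M2) and \eqref{eqn:entry}, $v(P_{II'}/\pi_b)$ is non-negative and at least $(I+I'-Mb)/2M-O(1)$. The deletion lowers $\|\zeta,\xi\|$ by
\begin{equation*}
(I+I'-2n)/M=2\ell_b+(I+I'-Mb-1)/M.
\end{equation*}
It removes a defect above $Mb/2$ and creates at most one defect, which is at most $n$ and has smaller distance. In particular, no $\kappa(t)$ increases.

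Now let $\varepsilon=-1$. Let $\chi$ be the set of $I\le Mb$ with $I\notin\zeta$ and $I^*\notin\xi$. Let $W_\chi$ be obtained from $W$ by setting the rows outside $\chi$ to zero. Define
\begin{equation*}
\Omega^b_{\zeta\xi}=\pm\frac{\det(U+\phi W_\chi)_{\zeta\cup\chi,\,\xi\cup\chi^*}}{\det(\phi W)_{\chi\chi^*}}\cdot\frac{\mu_n^{\,n-|\zeta|}}{g_n}.
\end{equation*}
Consider the vectors in $\ker(U_b+W)\subset V_b^M$ whose $I^*$-th coordinate vanishes for all $I\in\zeta\cap[1,Mb]$. They form a space of dimension at least $pmb-|\zeta|$. They are supported on $\xi\cup\chi^*$, and at $y=b$ they are killed by the matrix in the numerator. So $\Omega^b_{\zeta\xi}$ is regular at $b$. Here $\mu_n/(\phi\pi_b)=\alpha$, so expanding gives a sum over $\chi'\subset\chi$ of unit multiples of $\alpha^{|\chi'|}\Omega_{\zeta\cup\chi',\,\xi\cup\chi'^*}$. We choose the sign so that $\Omega_{\zeta\xi}$ has coefficient $1$. Adjoining a row $I$ and the column $I^*$ lowers $\|\zeta,\xi\|$ by $2\ell_b$. It removes a defect in $[1,Mb/2]$ and creates at most one defect, which is above $n$ and has smaller distance.

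In both cases this proves the first expansion in (a). The second follows by iterating it. Part (c) follows term by term. By Lemma \ref{lemma:L}, $v_\D(\alpha)=L_n(b)\ge0.98\,\ell_b-C$. So each term has $v_\D\ge0.49\|\zeta,\xi\|-C(1+j)$ by Proposition \ref{prop:hodge}, and (b) follows from \eqref{eqn:defects}.
\end{proof}

\begin{definition}
Let $\lambda\ge1$. A point $y\in\D$ is \emph{$\lambda$-tame} at $n$ if
\begin{equation}\label{eqn:tame}
v_{b'}(y)\le\max(\lambda,\ell_{b'}/10)
\end{equation}
for every active $b'$. It is \emph{$\lambda$-tame away from $b$} if this holds for every active $b'\ne b$.
\end{definition}

\begin{proposition}\label{prop:tame}
Put $T=\|\zeta,\xi\|$. Either let $F=\Omega_{\zeta\xi}$ and let $y,y'$ be $\lambda$-tame, or let $F=\Omega^b_{\zeta\xi}$ and let $y,y'$ be $\lambda$-tame away from $b$. In (a) and (b), \eqref{eqn:tame} is needed only when $\ell_{b'}\le T$.
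\begin{enumerate}
\item $v(F(y))\ge T/3-C\lambda^2$. If Lemma \ref{lemma:orders}(b) holds for $F$ and an edge $n_0$ of some $b'$ that satisfies \eqref{eqn:tame}, then $\bigl||\zeta|-n_0\bigr|\,v_{b'}(y)$ may be added to the right-hand side.
\item $v(F(y)-F(y'))\ge v_y(y')-C\lambda^2$.
\item Let $y,y'$ be $\lambda$-tame away from $b$, with $v_y(y')\ge r\ge0$. If $b$ is active, assume that $L_n(b)\ge r+\max(v_b(y),v_b(y'))$. Then
\begin{equation*}
v(\Omega_{\zeta\xi}(y)-\Omega_{\zeta\xi}(y'))\ge r-C\lambda^2.
\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
Multiplying or dividing by $\delta_{b'}$ does not change $v_\D$. Clearing poles gives
\begin{equation*}
v(F(y))\ge0.48\,T-C-\sum_{b'}\kappa(\ell_{b'})v_{b'}(y),
\end{equation*}
where every $b'$ in the sum satisfies \eqref{eqn:tame}. Dividing out zeros gives the extra term in (a). A defect with distance $t$ is counted only for those $b'$ with $\ell_{b'}\le t$. They lie among at most $4t/q+1$ consecutive members of $\cP$, so the defect contributes at most $4t/q+\max(\lambda,t/10)$. The sum is thus at most $0.11\,T+\lambda\kappa(0)$, and (a) follows from \eqref{eqn:defects}.

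For $\ell_{b'}\le T$, condition \eqref{eqn:tame} persists on the open disc $v_y(\cdot)>\max(\lambda,T/10)$. If $y'$ lies in this disc, (b) follows from (a) and Schwarz's lemma. If not, it follows from (a) at $y$ and at $y'$. Part (c) follows from (a), (b), and Proposition \ref{prop:removal}(a).
\end{proof}

\section{Non-vanishing near a given weight}\label{sec:base}

So far we have only bounded minors from above. We now show that they do not cancel too much. For a base index $n$, put
\begin{equation*}
\Theta_n(y)=\sum_\zeta(-t)^{|\zeta|-n}\Omega_{\zeta\zeta}(y),
\end{equation*}
a Laurent series in $t$. We write $\Omega_\emptyset$ for the function $\Omega_{\zeta\zeta}$ with $\zeta=[1,n]$. The natural test point is $y=b$ with $n=Mb$, where $U$ is block triangular. When $b$ is $p$-adically close to a small integer $d$, however, there is a pole at $2b-d$ that is just as close. We treat that case first.

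\begin{lemma}\label{lemma:integer}
Let $d\in b_\circ+q\Z$ and $\lambda\ge1$. There is an integer $s>|d|$ with the following property. Let $J_0\in q\Z_{>0}$ satisfy $v(J_0/q)=s$, and put $n=M\min(J_0,J_0+d)$. If $v_d(y)\ge2s$ and $y$ is $\lambda$-tame at $n$ away from $d+2J_0$, then $v(\Theta_n(y))\le s$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $d$ and $\lambda$. Suppose there is a counterexample $(J_0,y)$ for every large $s$. We will show that a subsequence of the series $\Theta_n(y)$ has a non-zero limit, which is a contradiction. Put
\begin{equation*}
b_1=d+J_0,\quad b_2=d+2J_0,\quad b_3=d+(p+1)J_0,\quad b_4=d+(p+1)J_0/p.
\end{equation*}
These lie in $\cP$. Split the indices into the blocks $\cL=[1,n]$, $\cM=[n+1,n+M|d|]$, and the rest, $\cR$. We use Proposition \ref{prop:removal} with $b=b_2$, for which $\varepsilon=1$ and $\ell_b=O(1)$. The involution $w$ preserves $\cM$ and exchanges $\cL$ with the beginning of $\cR$. Since $(p-1)J_0/q\in\mathcal U_n(b_2)$, we have $L_n(b_2)=s+O(1)$. Thus $\alpha(y)=\alpha_0J_0/(y-b_2)$ with $v(\alpha_0)=O(1)$.

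\emph{Passing to the limit.} Label a pair $(\zeta,\xi)$ by the positions of its defects relative to $n$. As $\cO$ is compact, we may assume that $\alpha_0$, each entry of $w$, and each $\Omega^{b_2}_{\zeta\xi}(b_2)$ converge. By Proposition \ref{prop:tame}(b), $\Omega^{b_2}_{\zeta\xi}$ has the same limit at $y$, $b_1$, $b_3$, and $b_4$. By Proposition \ref{prop:removal}(d), the limits of $\Omega_{\zeta\xi}$ at these four points are values of a single polynomial in $\alpha$. The values of $\alpha$ are, respectively,
\begin{equation*}
-\alpha_0/2,\qquad\alpha_1=-\alpha_0,\qquad\alpha_3=\alpha_0/(p-1),\qquad\alpha_4=-p\alpha_0/(p-1).
\end{equation*}
Propositions \ref{prop:removal}(a) and \ref{prop:tame}(a) give
\begin{equation}\label{eqn:decay}
v(\Omega_{\zeta\xi}(y))\ge\|\zeta,\xi\|/4-C.
\end{equation}
So the limit of $\Theta_n(y)$ may be taken term by term.

\emph{The limit of $\Omega_\emptyset=\Omega^{b_2}_\emptyset$ is not zero.} For $d\le0$ we have $n=Mb_1$, and this is Lemma \ref{lemma:touch}. Let $d>0$ and $\zeta=[1,Mb_1]=\cL\cup\cM$. The function $\Delta_{\zeta\zeta}/g_{Mb_1}$ is analytic and uniformly bounded on $\D$. Its valuation is bounded at $b_1$, and hence at $b_2$. By \eqref{eqn:ratio}, $\Omega_{\zeta\zeta}$ is this function times $\delta_{b_3}^{pmd}\delta_{b_4}^{md}\delta_{b_2}^{-Md}$, times a factor of bounded valuation at $b_2$. So $\alpha^{-Md}\Omega_{\zeta\zeta}$ has bounded valuation at $b_2$. By Proposition \ref{prop:removal}(d), its value there is a unit times $\Omega_\emptyset(b_2)$.

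\emph{The shape of the limit.} Put $\mathbf U=U/\mu_n$ and write $\bullet=\cM\cup\cR$. Define
\begin{equation*}
Z=\mathbf U_{\cL\cL}^{-1},\quad X=Z\mathbf U_{\cL\bullet},\quad Y=\mathbf U_{\bullet\cL}Z,\quad S=\mathbf U_{\bullet\bullet}-\mathbf U_{\bullet\cL}Z\mathbf U_{\cL\bullet}.
\end{equation*}
Up to sign, the minors of $\smat ZXYS$ are the ratios $\Omega_{\zeta\xi}/\Omega_\emptyset$. Row operations on $1-t\mathbf U$ give
\begin{equation}\label{eqn:schur}
\Theta_n=\Omega_\emptyset\det\begin{pmatrix}1-t^{-1}Z&X\\-Y&1-tS\end{pmatrix}.
\end{equation}
Define $X',Y',S'$ in the same way from $\mathbf U+\alpha w$, which has the same $\cL\cL$-block. In the limit, $Z,X',Y',S'$ do not depend on $\alpha$, and
\begin{gather*}
X=X'-\alpha Zw,\qquad Y=Y'-\alpha wZ,\\
S=S'-\alpha w_{\cM\cM}+\alpha wX'+\alpha Y'w-\alpha^2wZw .
\end{gather*}
There are two sources of zeros. By Proposition \ref{prop:hodge}(b), and because $v_\D(\alpha)\to\infty$, the entries of $X'$ and $S'$ with row degree $<J_0$ and column degree $\ge J_0$ tend to $0$. By (M1), the entries of $Y$ and $S$ with row degree $\ge b_1$ and column degree $<b_1$ vanish at $\alpha=\alpha_1$. It follows that in the limit, for all $\alpha$,
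\begin{equation*}
X_{\cL\cR}=-\alpha Zw,\quad Y_{\cR\cL}=(\alpha_1-\alpha)wZ,\quad S_{\cR\cR}=S'_{\cR\cR}+\alpha(\alpha_1-\alpha)wZw .
\end{equation*}
In the same way, $X_{\cL\cM}=0$ and $S_{\cR\cM}=0$ if $d>0$, while $Y_{\cM\cL}=0$ and $S_{\cM\cR}=0$ if $d<0$. In particular $S$ is block triangular.

By Lemma \ref{lemma:orders}(b), the rank of $S$ is at most $mb_3-n$ at $\alpha_3$, and at most $pmb_4-n$ at $\alpha_4$. These two numbers add up to $M|d|$. On the other hand, $S_{\cM\cM}(\alpha_4)-S_{\cM\cM}(\alpha_3)=(\alpha_3-\alpha_4)w_{\cM\cM}$ has rank $M|d|$. So $S_{\cM\cM}$ alone attains both bounds, which forces $S_{\cR\cR}(\alpha_3)=0$. Hence $S_{\cR\cR}$ is a scalar multiple of $wZw$ for every $\alpha$.

Identify $\cR$ with $\cL$ by $w$. The limit $Z$ is compact by \eqref{eqn:decay}. The limit of \eqref{eqn:schur} at $y$ is therefore
\begin{equation*}
\Omega_\emptyset\det(1-tS_{\cM\cM})\prod_{\beta}\bigl((1-\beta/t)(1-c\beta t)+c'\beta^2\bigr)
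\end{equation*}
for some scalars $c,c'$, where $\beta$ runs over the non-zero eigenvalues of $Z$. This is a convergent product of non-zero Laurent polynomials, so it is not zero.
\end{proof}

Fix $\omega\in\cO_{\C_p}$ whose reduction is not in $\mathbf F_p$. For $x\in\D\cap\Z_p$ and an integer $r\ge0$, put $x^{(r)}=x+qp^r\omega$. Then $v_b(x^{(r)})=\min(r,v_b(x))$ for all $b\in\cP$.

\begin{lemma}\label{lemma:class}
Let $x\in\D\cap\Z_p$. There are a constant $E=E(x)$ and arbitrarily large integers $\rho$, each with a residue class modulo $qp^\rho$, such that for all large $J$ in the class:
\begin{enumerate}
\item $v_b(x)\le E\log\rho$ whenever $\ell_b(MJ)\le100\rho$;
\item $v(\Theta_{MJ}(x^{(\rho)}))\le E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $x\notin b_\circ+q\Z$. Let $d_t\in b_\circ+q\Z$ have least absolute value subject to $v_{d_t}(x)\ge t$. Then $|d_t|\to\infty$, and we take $\rho=\floor{|d_t|/202}$. For $d\in b_\circ+q\Z$ with $|d|\le201\rho$, we have $v_d(x)=v_d(d_t)=O(\log\rho)$. Take the class of $J\in\cP$ with $v_J(x)\ge\rho$. Writing $b=2J-d$ gives (a).

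Let $\Theta'$ be the part of $\Theta_{MJ}$ coming from those $\zeta$ whose defects all have distance at most $\rho^{1/3}$. For them $\|\zeta,\zeta\|\le C\rho^{2/3}$. By (M1), $\Theta'(J)/\Omega_\emptyset(J)$ is a polynomial in $t^{-1}$ times a polynomial in $t$, each with constant term $1$. So $v(\Theta'(J))\le C$ by Lemma \ref{lemma:touch}. By Proposition \ref{prop:tame}, both $\Theta'(x^{(\rho)})-\Theta'(J)$ and $(\Theta_{MJ}-\Theta')(x^{(\rho)})$ have valuation at least $\rho^{1/3}/3-C\log^2\rho$. This proves (b).

Now let $x=d\in b_\circ+q\Z$. For $s\ge1$ and $\rho$ large, take $J=\min(J_0,J_0+d)$, where $J_0\in q\Z$ and $(2p+1)J_0/q\equiv p^s\bmod p^\rho$. If $b=d+2J_0+qu$ with $u\ne0$, then
\begin{equation*}
v_b(x^{(\rho)})=\min\bigl(\rho,\,v(2p^s+(2p+1)u)\bigr)\le\log_p((2p+3)|u|).
\end{equation*}
For $u=0$ the valuation is at most $s+1$. This gives (a). It also shows that $x^{(\rho)}$ is $\lambda$-tame away from $d+2J_0$, with $\lambda$ independent of $s$ and $\rho$. Choosing $s$ by Lemma \ref{lemma:integer} gives (b).
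\end{proof}

\begin{proposition}\label{prop:interval}
There is a constant $C_0$ with the following property. Let $\lambda\ge1$, let $b\in\cP$, and let $\mathcal I$ be an interval of at least $C_0\lambda$ positive integers. Let $y\in\D$ satisfy $v_x(y)\ge C_0$ for some $x\in\D\cap\Z_p$. Suppose that, at each $n\in\mathcal I$, the point $y$ is $\lambda$-tame away from $b$, and that $L_n(b)\ge v_b(y)+C_0$ if $b$ is active. Then $v(R_n(y))\le C_0$ for some $n\in\mathcal I$.
\end{proposition}
\begin{proof}
For each $x$, choose $\rho$ in Lemma \ref{lemma:class} to be large compared with $E(x)$, and put $\lambda_1=E\log\rho$. Finitely many of the discs $v_x(\cdot)\ge\rho$ cover $\D\cap\Z_p$. We may therefore fix $x$ and $\rho$, assume $v_x(y)\ge\rho$, and let $C_0$ depend on them.

About $|\mathcal I|/(3Mqp^\rho)$ members $J$ of the residue class have $MJ$ in the middle third of $\mathcal I$. We claim that $y$ is $\lambda_1$-tame away from $b$ at one of these indices $MJ$. By Lemma \ref{lemma:class}(a), a failure comes from some $b'$ with
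\begin{equation*}
10\rho<\ell_{b'}(MJ)/10<v_{b'}(y)\le\lambda.
\end{equation*}
Such a $b'$ excludes $O(v_{b'}(y))$ values of $J$. All these $b'$ lie in an interval of length $O(|\mathcal I|)$. Apart from one closest to $y$, only $O(|\mathcal I|p^{-j})$ of them have $v_{b'}(y)\ge j$. So at most $C\lambda+C|\mathcal I|\sum_{j\ge10\rho}jp^{-j}$ values of $J$ are excluded. This proves the claim when $\rho$ and then $C_0$ are large.

Take such an $n=MJ$. By Lemma \ref{lemma:class}(b), the coefficient of some $t^a$ in $\Theta_n(x^{(\rho)})$ has valuation at most $E$. By Proposition \ref{prop:tame}(a) and \eqref{eqn:defects}, $|a|\le C\lambda_1$. Since $v_b(x^{(\rho)})\le v_b(y)$ and $\rho-C\lambda_1^2>E$, Proposition \ref{prop:tame}(c) shows that this coefficient has the same valuation at $y$. It equals $\pm R_{n+a}\,g_{n+a}/(g_n\mu_n^a)$. By \eqref{eqn:ratio} and Lemma \ref{lemma:class}(a), the valuation of $g_{n+a}/(g_n\mu_n^a)$ at $y$ is at least $-C\lambda_1^3$. So $n+a$ is the required index.
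\end{proof}

\section{Non-vanishing at the edges}\label{sec:edges}

Proposition \ref{prop:interval} finds a useful index within $O(\log b_0)$ of an edge of $b_0$. In this section we find one much closer.

Let $r_0$ be a large constant. We call $(b_0,n_0,r)$ \emph{admissible} if $n_0$ is an edge of $b_0\in\cP$, $r\ge r_0$ is an integer, and
\begin{equation*}
v_b(b_0)\le r^{1/4}\quad\text{for all $b\in\cP$ with $\ell_b(n_0)\le20r$.}
\end{equation*}
This forces $\ell_{b_0}(n_0)>20r$, so $n_0\ge r/C$. An index $n$ is \emph{good} for the triple if $v(R_n(b_0^{(r)}))\le r^{2/3}$.

\begin{theorem}\label{thm:edges}
For every admissible $(b_0,n_0,r)$, each of the intervals $[n_0-A,n_0]$ and $[n_0,n_0+A]$ contains a good index, where $A=C^{1+\log^*r}$.
\end{theorem}
\begin{proof}
Let $A(r)\ge1$ be the least integer that works for all admissible triples with last entry at most $r$. Proposition \ref{prop:interval}, with $\lambda=r^{1/4}$ and an inactive $b$, gives
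\begin{equation}\label{eqn:crude}
A(r)\le Cr^{1/4}.
\end{equation}
We will prove that, for large $r$,
\begin{equation}\label{eqn:recursion}
A(r)\le C\,A\bigl(\floor{\log^5(20r)}\bigr).
\end{equation}
Two applications of \eqref{eqn:recursion} replace $r$ by a number below $\log r$, so the theorem will follow.

Fix an admissible triple and put $y=b_0^{(r)}$. By \eqref{eqn:crude} we may assume $r$ is large. Among the $b$ with $\ell_b(n_0)\le20r$, choose one for which $s=v_b(b_0)$ is largest, and put $\ell=\ell_b(n_0)$. Every other $b'$ in this range has $v_{b'}(y)\le v_{b'}(b)\le\log_p|b-b'|$, and all $b'$ have $v_{b'}(y)\le r$. Hence
\begin{equation}\label{eqn:y-tame}
\text{$y$ is $C\log(2+\ell_b(n))$-tame at $n$ away from $b$, if $|n-n_0|\le r$.}
\end{equation}
Put $u=(b_0-b)/q$ if $n_0=mb_0$, and $u=p(b-b_0)/q$ if $n_0=pmb_0$. Then $v(u)\in\{s,s+1\}$. Put $n_1=Mb-n_0$, so that
\begin{equation*}
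\{n_0,n_1\}=\{mb+mqu,\ pmb-mqu\}.
\end{equation*}
Call these two numbers $n_-\le n_+$. If $b$ is active at $n$, and either $n\le n_-$ or $n>n_+$, then $u\in\mathcal U_n(b)$. So for such $n$,
\begin{equation}\label{eqn:outside}
L_n(b)\ge s+\ell_b(n)-C\log(2+\ell_b(n)).
\end{equation}

\smallskip\noindent\emph{Step 1: cases with no loss.}
Let $\ell_0$ be a large constant. If $\ell\le\ell_0$, then \eqref{eqn:y-tame} and \eqref{eqn:outside} let us apply Proposition \ref{prop:interval} to intervals at bounded distance on either side of $n_0$. So assume $\ell>\ell_0$. Put
\begin{equation*}
r'=\floor{\log^5\ell},\qquad A'=A(r')\le C\log^{5/4}\ell .
\end{equation*}
The triple $(b_0,n_0,r')$ is admissible, since $20r'<\ell$. Let $n$ be good for it, with $|n-n_0|\le A'$. Suppose that $s\le\ell-\sqrt\ell$, or that $n$ is not strictly between $n_-$ and $n_+$. By Lemma \ref{lemma:L} or \eqref{eqn:outside}, Proposition \ref{prop:tame}(c) applies to $y$ and $b_0^{(r')}$, for one of the base indices $n$ and $n+1$. It gives
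\begin{equation*}
v\bigl(R_n(y)-R_n(b_0^{(r')})\bigr)\ge r'-C\log^2\ell>r'^{2/3}.
\end{equation*}
Thus $v(R_n(y))\le r'^{2/3}$, and $n$ is good for $(b_0,n_0,r)$.

It remains to find a good index in $[n_-,n_+]$, within $CA'$ of $n_0$, when $s>\ell-\sqrt\ell$. We assume this inequality from now on. Then $\ell\le2s\le2r^{1/4}$ and $b\ge r/C$.

\smallskip\noindent\emph{Step 2: the opposite edge.}
One of $b+qu$ and $b-qu/p$ is $b_0$. Call the other $b_1$. Then $n_1$ is an edge of $b_1$, and $v_{b_1}(y)=v(u)-1$. By the estimates preceding \eqref{eqn:y-tame}, the triple $(b_1,n_1,r')$ is admissible. Moreover, $b_1^{(r')}$ has the same valuations $v_{b'}$ as $b_0^{(r')}$. The argument of Step 1 therefore provides an index $n_2$, not strictly between $n_-$ and $n_+$, with
\begin{equation}\label{eqn:n2}
|n_2-n_1|\le A',\qquad v(R_{n_2}(y))\le r'^{2/3}.
\end{equation}

We record a fact about the factors of \eqref{eqn:ratio} for $|n-n_0|\le C\ell$. A weight $b'\ne b_0,b_1$ with an edge in this range is $b+qu'$ or $b-qu'/p$, with $0<|u'-u|\le C\ell$. A weight $b'\ne b$ with center in this range has $|b'-b|\le C\ell$. Consequently:
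\begin{equation}\label{eqn:factors}
\parbox{0.8\textwidth}{each factor $\delta_{b'}$ with $b'\ne b,b_0,b_1$ has one and the same valuation, of size $O(\log\ell)$, at the points $b$, $y$, $b_0^{(r')}$, and $b_1^{(r')}$.}
\end{equation}

\smallskip\noindent\emph{Step 3: a factorization.}
From now on the base index is $n=n_-+1$, so $\varepsilon=1$. Write $\mu=\mu_n$ and $2K=n_+-n_-$. The integer $u$ lies just outside $\mathcal U_n(b)$, so Lemma \ref{lemma:L} gives $L_n(b)=\ell+O(\log\ell)$. Functions are evaluated at $y$ unless we say otherwise. Put
\begin{equation*}
e=-v(\alpha)=s-\ell+O(\log\ell)\ge-2\sqrt\ell .
\end{equation*}
Let $F(z)=\sum F_az^a$ be the part of $\Theta_n$ coming from the sets $\zeta\subset[1,Mb]$, written in the variable $z=\alpha t$. The point $y$ is $s$-tame at $n$. So for $|a|\le C\ell$, Proposition \ref{prop:tame}(a) gives
\begin{equation}\label{eqn:Fa}
F_a\equiv(-\alpha)^{-a}G_aR_{n_-+a},\qquad G_a:=\frac{g_{n_-+a}}{g_{n_-}\mu^a},
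\end{equation}
up to an error of valuation at least $r/C-Cs^2$. This error will always be negligible, because $r\ge s^4$.

On the first $Mb$ coordinates put $\mathbf U'=U/\mu+\alpha w$. Since $w^2=1$,
\begin{equation*}
\det(1-tU/\mu)=(1-z^2)^{Mb/2}\det\bigl(1+\eta\,(1-zw)\mathbf U'\bigr),\qquad\eta:=\frac{-z}{\alpha(1-z^2)}.
\end{equation*}
The Cauchy--Binet formula and Proposition \ref{prop:removal}(d) give
\begin{equation}\label{eqn:factorization}
F=(1-z^2)^Kf,\qquad f=\sum_{a\in\Z,\ j\ge0}f_{aj}\,\eta^az^j,
\end{equation}
where the sum is finite and
\begin{equation*}
\sum_jf_{aj}z^j=\sum_{\substack{\zeta,\xi\subset[1,Mb]\\|\zeta|=|\xi|=n_-+a}}\det(1-zw)_{\xi\zeta}\ \Omega^b_{\zeta\xi}.
\end{equation*}
A pair that contributes to $z^j$ has at least $j$ defects above $Mb/2$. For $a<0$ we may also use the zero at whichever of $b_0,b_1$ has the edge $n_-$. Both weights satisfy \eqref{eqn:tame}, since $\ell_{b_0}(n)\ge10r$ and $\ell_{b_1}(n)\ge r/C$. Thus Proposition \ref{prop:tame}(a) yields
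\begin{equation}\label{eqn:faj}
v(f_{aj})\ge j\ell/4+\max(0,-a)(s-1)-C\log^2\ell .
\end{equation}

In the other direction, we claim that
\begin{equation}\label{eqn:a0}
v(f_{a_00})\le r'\quad\text{for some $0\le a_0\le A'$.}
\end{equation}
Let $i\in\{0,1\}$ be such that $n_i=n_-$, and take $n_-+a_0$ good for $(b_i,n_i,r')$. Let $\zeta$ run over the sets of size $n_-+a_0$. At $b_i^{(r')}$, \eqref{eqn:factors} shows that $\sum\Omega_{\zeta\zeta}=G_{a_0}R_{n_-+a_0}$ has valuation at most $r'^{2/3}+CA'^2\log\ell<r'/2$. The same holds there for $\sum\Omega^b_{\zeta\zeta}$, because $v(\alpha)\ge\ell/2$ at that point. By Proposition \ref{prop:tame}(b) it holds for $\sum\Omega^b_{\zeta\zeta}$ at $y$. The sets $\zeta\not\subset[1,Mb]$ are negligible, so \eqref{eqn:a0} follows.

We now look for an exponent $a$ such that
\begin{equation}\label{eqn:goal}
0\le a\le2K,\qquad|n_-+a-n_0|\le CA',\qquad v(F_a)\le Cs^2 .
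\end{equation}
This will finish the proof. Indeed, \eqref{eqn:ratio} and \eqref{eqn:factors} give $v(G_a)\ge-Cs^2\log s$. Then \eqref{eqn:Fa} gives $v(R_{n_-+a})\le Cs^2\log s\le r^{2/3}$.

\smallskip\noindent\emph{Step 4: the case $e\le2\sqrt\ell$.}
Put $\beta=\lceil3\sqrt\ell\,\rceil$ and $\varrho=\beta-e\in(0,6\sqrt\ell)$. Use the Gauss valuation on the circle $v(z)=\varrho$ if $n_0=n_-$, and on $v(z)=-\varrho$ if $n_0=n_+$. In both cases $v(\eta)=\beta$. By \eqref{eqn:faj}, the terms of $f$ with $j\ge1$ or $a<0$ have valuation at least $\ell/8$. The terms with $a>A'$ have valuation at least $(A'+1)\beta-C\log^2\ell$. Both bounds exceed $A'\beta+r'$. So by \eqref{eqn:a0}, the terms of least valuation have $j=0$ and $0\le a\le A'$.

On our circle, $(1-z^2)^K\eta^a$ has a single dominant monomial. Its exponent is $a$ if $n_0=n_-$ and $2K-a$ if $n_0=n_+$. These exponents are distinct, so there is no cancellation. A dominant coefficient of $F$ has valuation $O(\ell^{3/2})$, and its exponent satisfies \eqref{eqn:goal}.

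\smallskip\noindent\emph{Step 5: the case $e>2\sqrt\ell$.}
Here we work on the unit circle, where $f$ has Gauss valuation $v(F)$. We first prove that
\begin{equation}\label{eqn:vF}
v(F)\le CA'\min(e,\ell).
\end{equation}

Write $f=f_0(z^2)+zf_1(z^2)$, where $f_0,f_1$ are rational functions with poles only at $0,1,\infty$. For $\varrho\ge0$, let $\psi(\varrho)$ be the smaller of their Gauss valuations on the circle $v(1-z^2)=\varrho$. Then $\psi$ is concave and $\psi(0)=v(F)$. For $\varrho>0$, it differs by at most $v(2)$ from the least valuation of $f(z)$ on $v(1-z^2)=\varrho$. On that set $v(z)=0$, and $\eta$ takes every value of valuation $e-\varrho$. Put $\beta=\lceil\sqrt\ell\,\rceil$. Then \eqref{eqn:faj} and \eqref{eqn:a0} give
\begin{equation*}
\psi(e)\ge-C\log^2\ell,\qquad\psi(e-\beta)\le A'\beta+r' .
\end{equation*}
For the second inequality, note again that the terms with $j\ge1$ or $a<0$ have valuation at least $\ell/8$. Concavity now gives $\psi(0)\le(A'+1)e$.

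For the bound in terms of $\ell$ we use the index $n_2$ of \eqref{eqn:n2}. Put $a_1=|n_2-n_1|$. If $n_1=n_-$, then \eqref{eqn:ratio} and \eqref{eqn:factors} give $v(G_{-a_1})=a_1s+O(A'^2\log\ell)$. So
\begin{equation*}
v(F_{-a_1})\le a_1(s-e)+O(\ell)\le CA'\ell.
\end{equation*}
Suppose instead that $n_1=n_+$. By \eqref{eqn:factors} and the symmetry in Lemma \ref{lemma:L},
\begin{equation*}
v(\mu_j/\mu)+v(\mu_{Mb+1-j}/\mu)=2L_n(b)-2s+O(1)=-2e+O(1)
\end{equation*}
for $n_-<j\le Mb/2$. Summing gives $v(G_{2K})=-2Ke+O(\ell)$. Taking $j=n_-+1$ and then using \eqref{eqn:ratio}, we get $v(\mu_j/\mu)=s-2e+O(A'\log\ell)$ for $n_+<j\le n_2$. So again $v(F_{2K+a_1})\le a_1(s-e)+O(\ell)\le CA'\ell$. This proves \eqref{eqn:vF}.

On the unit circle $v(\eta)=e$, and $s-1-e\ge\ell/2$. By \eqref{eqn:faj}, the term $f_{aj}\eta^az^j$ has valuation at least
\begin{equation*}
(|a|+j)\min(e,\ell)/4-C\log^2\ell.
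\end{equation*}
By \eqref{eqn:vF}, there is an integer $B\le CA'$ such that this exceeds $v(F)$ unless $|a|,j\le B$. Divide \eqref{eqn:factorization} by a scalar of valuation $v(F)$ and reduce modulo the maximal ideal. The result is
\begin{equation*}
z^{-B}(1-z^2)^{K-B}\,\overline P(z),
\end{equation*}
where $\overline P$ is a non-zero polynomial of degree at most $5B$. So among the exponents $a$ with $v(F_a)=v(F)$, the least is $O(A')$ and the greatest is $2K+O(A')$.

Take the least if $n_0=n_-$, and the greatest if $n_0=n_+$. If this exponent $a$ were outside $[0,2K]$, the zero at $b_0$ in Proposition \ref{prop:tame}(a) would give $v(F_a)\ge r-Cs^2$, contrary to \eqref{eqn:vF}. So $a$ satisfies \eqref{eqn:goal}, and \eqref{eqn:recursion} is proven.
\end{proof}

\begin{corollary}\label{cor:edges}
Let $b_0\in\cP$ be large, let $x\in\D$ satisfy $v_{b_0}(x)\ge\log^5b_0$, and put $A=C^{1+\log^*b_0}$. Then each of $[mb_0-A,mb_0]$ and $[pmb_0,pmb_0+A]$ contains an $n$ with $v(R_n(x))\le\log^4b_0$.
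\end{corollary}
\begin{proof}
With $r=\floor{\log^5b_0}$, both edges of $b_0$ give admissible triples. Take a good $n$ in the stated interval. Use the base index $n$ for the first interval and $n+1$ for the second. Then $b_0$ is not active, and all active weights are $O(b_0)$. So $x$ and $b_0^{(r)}$ are $C\log b_0$-tame, and Proposition \ref{prop:tame}(b) applies.
\end{proof}

\section{Constancy of slopes}\label{sec:gm}

\begin{theorem}\label{thm:gm}
There is a constant $C=C(p,N)$ such that $\GM(h)\le C^{1+\log^*h}h$ for all rational $h\ge1$, and $\GM(h)\ge h/C$ for all large integers $h$.
\end{theorem}
\begin{proof}
The part of the Newton polygon of $\det(1-tU_y)$ below any fixed slope is locally constant in $y$. So Lemma \ref{lemma:reduction} and the compactness of $\Z_p$ take care of bounded $h$. Assume $h$ is large, and fix $x\in\cP$.

Let $t_0$ be the least integer with $qp^{t_0}\ge3(p+1)h$. Let $b_0$ be the least member of $\cP$ congruent to $x$ modulo $qp^{t_0}$, and put $\rho=v_{b_0}(x)-t_0\in[0,\infty]$. Suppose $n\le3Mh$. Then every active $b\ne b_0$ has $v_b(x)<t_0$. As a function of a real variable $b$, $m_n(b)$ is piecewise linear, with three corners, bounded slopes, and integral $(p-1)^2n^2/(2pM)$. Hence
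\begin{equation*}
\sum_{b\equiv x\bmod qp^j}m_n(b)=\frac{(p-1)^2n^2}{2pMqp^j}+O(p^j).
\end{equation*}
Summing over $1\le j\le t_0$, and reading $\infty\cdot0$ as $0$, we get
\begin{equation}\label{eqn:Psi}
v(g_n(x))-nh=\Psi(n)+O(h),\qquad\Psi(n):=\frac{n^2}{2M}-nh+\rho\,m_n(b_0).
\end{equation}
Define $\rho'$ and $J$ as follows.
\begin{itemize}
\item[(i)] If $\frac{b_0}{p+1}<h\le\frac{b_0}2$, put $\rho'=\min(\rho,\,h-\frac{b_0}{p+1})$ and $J=h-\rho'$.
\item[(ii)] If $\frac{b_0}2<h<\frac{pb_0}{p+1}$, put $\rho'=\min(\rho,\,\frac{pb_0}{p+1}-h)$ and $J=h+\rho'$.
\item[(iii)] Otherwise, put $\rho'=0$ and $J=h$.
\end{itemize}
In all cases $2h/(p+1)\le J\le2h$.

\smallskip\noindent\emph{All coefficients are small.}
We claim that for all $n\ge0$,
\begin{equation}\label{eqn:upper}
v(c_n(y))-nh\ge\Psi(MJ)-O(h)\quad\text{whenever $v_{b_0}(y)\ge t_0+\rho'$.}
\end{equation}
On the disc $v_{b_0}(y)\ge t_0$, the right-hand side of \eqref{eqn:entry} is at least $\min(i,3h)$. Combine this with the zero at $b_0$ found in the proof of Lemma \ref{lemma:orders}. For $y$ as in \eqref{eqn:upper}, we find that $v(\Delta_{\zeta\zeta}(y))-|\zeta|h$ is at least
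\begin{equation*}
\sum_{I\in\zeta}\bigl(\min(\deg I,3h)-h\bigr)+\rho'\,\#\{I\in\zeta:I\le Mb_0,\ I^*\notin\zeta\}-\rho'mb_0 .
\end{equation*}
In case (iii) this is at least $-Mh^2/2-O(h)$, as required. In the other cases, indices above $Mb_0$ contribute non-negatively. We group the rest into pairs $\{I,I^*\}$, of degrees $i\le i^*$.

In case (i), a pair with both members in $\zeta$ contributes at least $-1$. So every pair contributes at least $\min(0,i-J)-1$, and the total is at least
\begin{equation*}
-MJ^2/2-\rho'mb_0-O(h).
\end{equation*}
In case (ii), every pair contributes at least $b_0-1-2h+\min(0,J-i^*)$. The total is at least
\begin{equation*}
\tfrac M2\bigl(b_0(b_0-2h)-(b_0-J)^2\bigr)-\rho'mb_0-O(h)=-MJ^2/2+\rho'pmb_0-O(h).
\end{equation*}
In both cases the main term is $\Psi(MJ)$, because either $\rho'=\rho$ or $m_{MJ}(b_0)=0$. This proves \eqref{eqn:upper}.

\smallskip\noindent\emph{Some coefficient is large.}
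Put $A=C^{1+\log^*h}$. We claim that for some $n$,
\begin{equation}\label{eqn:lower}
v(c_n(x))-nh\le\Psi(MJ)+O(Ah).
\end{equation}

Suppose first that we are in case (i) or (ii), that $\rho\ge\sqrt h$, and that $MJ$ is within $4M\sqrt h$ of an edge $n_0$ of $b_0$. Either $MJ=n_0$, or $\Psi$ is quadratic between $n_0$ and $MJ$ with its critical point at $MJ$. So $\Psi(n_0)=\Psi(MJ)+O(h)$. Corollary \ref{cor:edges} gives an $n$ within $A$ of $n_0$ with $m_n(b_0)=0$ and $v(R_n(x))\le h$. Then \eqref{eqn:lower} follows from \eqref{eqn:Psi}.

Otherwise, let $\mathcal I$ consist of the indices at distance between $2M\sqrt h$ and $3M\sqrt h$ from $MJ$. We take them below $MJ$ if $h\le b_0/2$, and above $MJ$ if not. Between $MJ$ and $\mathcal I$ the derivative of $\Psi$ is $O(\sqrt h)$, so $\Psi=\Psi(MJ)+O(h)$ on $\mathcal I$. The point $x$ is $t_0$-tame away from $b_0$ at each $n\in\mathcal I$. If $b_0$ is active at such an $n$, then $\rho'=\rho$ and $\ell_{b_0}(n)\ge\rho+\sqrt h$. By Lemma \ref{lemma:L}, this gives $L_n(b_0)\ge v_{b_0}(x)+C_0$. So Proposition \ref{prop:interval} applies, and \eqref{eqn:lower} holds even with $A=1$.

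\smallskip\noindent\emph{The upper bound.}
The disc in \eqref{eqn:upper} contains $x$. By Schwarz's lemma, \eqref{eqn:upper}, and \eqref{eqn:lower}, if $v_x(y)\ge t_0+\rho'+CAh$ then
\begin{equation*}
v(c_n(y)-c_n(x))-nh>\min_j\bigl(v(c_j(x))-jh\bigr)\quad\text{for all $n$.}
\end{equation*}
So Lemma \ref{lemma:reduction} applies to this disc about $x$. Since $t_0+\rho'=O(h)$, we get $\GM(h)=O(Ah)$.

\smallskip\noindent\emph{The lower bound.}
Let $h$ be a large integer. Take $b_0=2h+1$ and $x=b_0+qp^{t_0+\rho}$, where $\rho=\floor{ch}$ and $0<c<1/4$ is fixed. We are in case (i), with $MJ$ far from the edges. So \eqref{eqn:lower} holds with $A=1$, and
\begin{equation*}
\min_n\bigl(v(c_n(x))-nh\bigr)\le-Mh^2/2+C\rho h.
\end{equation*}
On the other hand, \eqref{eqn:entry} gives $v(c_n(x))\ge n^2/2M-O(n)$. Every minimizing $n$ is therefore within $C\sqrt{\rho h}$ of $Mh$. Summing over $\epsilon$, we get $d(x+1,h)\le C\sqrt c\,h$, with $C$ independent of $c$. But the $p$-new forms of weight $2h+2$ have slope $h$, and the dimension formula gives at least $h/C$ of them. So $d(x+1,h)<d(b_0+1,h)$ if $c$ is small enough, and then $\GM(h)>\rho$.
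\end{proof}

\begin{remark}
Replacing $\mathcal X$ by $\mathbf P^1(\Z/N)$ in Section \ref{sec:model} gives the same results for $\Gamma_0(Np)$, which is the setting of \cite{GM}.
\end{remark}

\section{Comparison to Gouv\^ea's bound}\label{sec:gouvea}

Taking $x=b_0$ in Corollary \ref{cor:edges} gives the second result of the introduction.

\begin{theorem}\label{thm:gouvea}
There is a constant $C=C(p,N)$ such that, for every $k\ge2$, at most $C^{1+\log^*k}$ eigenvalues of $T_p$ on $S_k(\Gamma_1(N))$, counted with multiplicity, have valuation greater than $\frac{k-1}{p+1}+C\log^4k$.
\end{theorem}
\begin{proof}
We may assume that $b=k-1$ is large and lies in $\cP$. Put $J=b/(p+1)$ and $\beta=J/p^\sigma$. With $\Phi_1$ as in the proof of Lemma \ref{lemma:L},
\begin{equation*}
v(\mu_{mb}(b))=\theta J+2\Phi_1(\beta)-\Phi_1((p+1)\beta/p)+O(1)=J+O(\log b).
\end{equation*}
Choose $n\in[mb-A,mb]$ by Corollary \ref{cor:edges}. By \eqref{eqn:ratio}, $v(\mu_n(b))=J+O(\log^2b)$. The point $b$ is $C\log b$-tame at $n$. So Proposition \ref{prop:tame}(a) gives
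\begin{equation*}
v(c_n(b))-v(c_j(b))\le(n-j)(J+C\log^4b)\quad\text{for all $j<n$.}
\end{equation*}
Hence $U_b$ has at least $mb-A$ slopes that are at most $J+C\log^4b$. They are less than $(b-1)/2$, so they occur in $V_b^M$.

Let $T$ be the restriction of $\Tr W$ to the image of $\Tr$, a space of dimension $mb$. From $U=W(\Tr-1)$, $W^2=\pi_b^2$, and $\Tr^2=(p+1)\Tr$, we get
\begin{equation*}
\det(1-tU_b\mid V_b^M)=(1-\pi_b^2t^2)^{Mb/2-mb}\det(1-tT+p\pi_b^2t^2).
\end{equation*}
So $U_b$ and $T$ have the same slopes below $(b-1)/2$. Thus at most $A$ slopes of $T$ exceed $J+C\log^4b$. As $\epsilon$ varies, the eigenvalues of $T$ include those of $T_p$ on $S_k(\Gamma_1(N))$, with multiplicity.
\end{proof}

Finally, let us locate the factor $C^{\log^*h}$. The proof of Theorem \ref{thm:gm} uses Corollary \ref{cor:edges} only when $k$ is congruent modulo $(p-1)p^{\lceil\sqrt h\,\rceil}$ to a weight that is at most $(p+1)h+1$. For every other $k$, precision $Ch$ suffices. Within Theorem \ref{thm:edges}, a constant factor is lost only in Step 5, and that step can recur at most $O(\log^*h)$ times. We do not know whether the loss can accumulate for actual modular forms.

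\begin{question}
Is the number of exceptions in Theorem \ref{thm:gouvea} bounded independently of $k$? Is $\GM(h)=O(h)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Arsovski} B.~Arsovski. Limiting measures of supersingularities. arXiv:1911.12220.

\bibitem{Bergdall} J.~Bergdall. Upper bounds for constant slope $p$-adic families of modular forms. arXiv:1708.03663.

\bibitem{BP} J.~Bergdall and R.~Pollack. Slopes of modular forms and the ghost conjecture. \emph{Int. Math. Res. Not. IMRN}, (4):1125--1144, 2019.

\bibitem{BrPa} C.~Breuil and V.~Pa\v sk\=unas. Towards a modulo $p$ Langlands correspondence for $\mathrm{GL}_2$. \emph{Mem. Amer. Math. Soc.}, 216, 2012.

\bibitem{Buzzard} K.~Buzzard. Eigenvarieties. In \emph{$L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. 320, pages 59--120, 2007.

\bibitem{BC} K.~Buzzard and F.~Calegari. A counterexample to the Gouv\^ea--Mazur conjecture. \emph{C. R. Math. Acad. Sci. Paris}, 338(10):751--753, 2004.

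\bibitem{Coleman} R.~F. Coleman. $p$-adic Banach spaces and families of modular forms. \emph{Invent. Math.}, 127:417--479, 1997.

\bibitem{Gouvea} F.~Q. Gouv\^ea. Where the slopes are. \emph{J. Ramanujan Math. Soc.}, 16:75--99, 2001.

\bibitem{GM} F.~Gouv\^ea and B.~Mazur. Families of modular eigenforms. \emph{Math. Comp.}, 58:793--805, 1992.

\bibitem{LTXZ} R.~Liu, N.~X. Truong, L.~Xiao, and B.~Zhao. Slopes of modular forms and geometry of eigencurves. arXiv:2302.07697.

\bibitem{LWX} R.~Liu, D.~Wan, and L.~Xiao. The eigencurve over the boundary of weight space. \emph{Duke Math. J.}, 166:1739--1787, 2017.

\bibitem{Ren} R.~Ren. Localized Gouv\^ea--Mazur conjecture. Preprint, 2022.

\bibitem{Wan} D.~Wan. Dimension variation of classical and $p$-adic spaces of modular forms. \emph{Invent. Math.}, 133:449--463, 1998.

\bibitem{Wang} L.~Wang. The local and global ghost theorems in the non-generic case. arXiv:2609.16714.

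\end{thebibliography}

\end{document}
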